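# LOCAL ERGODICITY AND THE PERIMETER OF INVARIANT SETS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local ergodic theorem for symplectic maps with singularities at every strictly monotone point, with no threshold on the expansion and no regularity of the singularity sets of the iterates. In dimension two we also remove the Sinai–Chernov Ansatz. An example shows that the noncontraction property cannot be removed. As an application, smooth dispersing billiards with finite horizon and no corners are ergodic in every dimension.

**CONTENTS**

0. Introduction
1. Hypotheses and statement of the results
2. The neighborhood and its unstable manifolds
3. Invariant sets have finite perimeter
4. Proof of local ergodicity
5. The tail bound
6. The tail bound without the Ansatz
7. Noncontraction cannot be dropped
8. Application to dispersing billiards

**SYMBOLS**

| Symbol | Meaning |
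|---|---|
| $\mathcal M,\ \mu$ | phase space of dimension $2d$, invariant volume |
| $\mathcal H$ | area, i.e. $(2d-1)$-dimensional Hausdorff measure |
| $\mathcal S^\pm$ | singularity sets |
| $\mathcal C,\ \mathcal C',\ \mathcal Q$ | sector, complementary sector, their quadratic form |
| $r^u,\ r^s$ | sizes of unstable and stable manifolds |
| $X^r,\ B(x,r)$ | open $r$-neighborhood of a set, open ball |
| $C$ | constants depending only on the system and the chosen neighborhoods |

## §0. INTRODUCTION

The Hopf method [H] rests on the fact that an invariant set is made both of stable and of unstable manifolds. In a discontinuous system these manifolds are cut by the singularities and can be arbitrarily short. Sinai [S] overcame this difficulty for dispersing billiards. His method was developed by Sinai and Chernov [SC] and by Krámli, Simányi and Szász [KSS].

Liverani and Wojtkowski [LW] made the method into a theorem on symplectic maps with an invariant bundle of sectors. A point has a neighborhood in one ergodic component if the coefficient of expansion $\sigma$ exceeds $3$ on a finite piece of its orbit. They assume regularity of the singularity sets of all iterates, proper alignment, a noncontraction property, and the Sinai–Chernov Ansatz. They observe that no known example calls for the threshold $3$ rather than $1$, and they ask whether the last two hypotheses are needed.

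Chernov [Ch] proved a related theorem in which alignment is replaced by transversality. Del Magno and Markarian [DM] allowed sectors defined only on an open set, and Fan and Hasselblatt [FH] recently adapted their theorem to lemon billiards. The theorem of [DM] retains the threshold $3$, the regularity of all singularity sets, and versions of the other three hypotheses. Chernov and Simányi [CSi] removed the Ansatz for planar semidispersing billiards.

Regularity is a real obstacle. Bálint, Chernov, Szász and Tóth [BCST] found that it fails in multidimensional billiards, and they repaired the theorem for algebraic scatterers. Bachurin, Bálint and Tóth [BBT] replaced algebraicity by a complexity condition, which has not been verified for any table of dimension three or more [NT]. The preprints [Si] announced that the Ansatz and algebraicity can be removed for all semidispersing billiards. We do not use them, and the later survey [Sz] retains both conditions.

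In this paper, keeping the globally defined sectors of [LW], we prove the following.

- The threshold $3$ can be replaced by $1$.
- Nothing need be assumed about the regularity of the singularity sets of the iterates.
- Alignment is needed only almost everywhere, and only after a time depending on the point.
- In dimension two, for $C^1$ sectors, the Ansatz is unnecessary.
- Without noncontraction the theorem is false.

The strongest statement one could hope for, with neither noncontraction nor the Ansatz, is therefore false. We fall short of a complete answer to the question of [LW] in two respects. We do not know whether the Ansatz is needed in dimension four and higher, or whether noncontraction is needed in dimension two.

We use no coverings by connecting rectangles. Instead we show that an invariant set has finite perimeter, and that its reduced boundary lies on the orbits of the singularities. By De Giorgi's theorem the set looks like a half-space near a typical boundary point. Stable manifolds must then cross from one side to the other, which is impossible.

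Sections 1–5 contain the proof under the Ansatz. The estimate of Section 5 adapts the tail bounds of [SC] and [LW, §13]. Section 6 uses the idea of [CSi] of replacing the endpoint of a short manifold by a foot point. Sections 7 and 8 can be read directly after Section 1.

## §1. HYPOTHESES AND STATEMENT OF THE RESULTS

**A. The phase space.** $\mathcal M$ is an open set with compact closure in a Riemannian manifold of dimension $2d$. It carries a symplectic form $\omega$, whose volume $\mu$ is at most a constant multiple of the Riemannian volume.

**B. The map.** The sets $\mathcal S^\pm$ are relatively closed in $\mathcal M$, and $T:\mathcal M\setminus\mathcal S^+\to\mathcal M\setminus\mathcal S^-$ is a symplectic $C^2$ diffeomorphism. Each closure $\overline{\mathcal S^\pm}$ is a finite union of compact subsets of $C^1$ hypersurfaces, and it meets $\partial\mathcal M$ in a set of zero area.

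We assume the Katok–Strelcyn conditions [KS]:

- the $r$-neighborhood of $\partial\mathcal M\cup\mathcal S^\pm$ has measure $O(r^\alpha)$ for some $\alpha>0$;
- $\log^+\|DT^{\pm1}\|$ is integrable;
- $\|D^2T^{\pm1}\|$ is bounded by a negative power of the distance to $\partial\mathcal M\cup\mathcal S^\pm$.

We write $\mathcal S_n^\pm$ for the set where $T^{\pm n}$ is undefined, and $\mathcal S^\pm_\infty=\bigcup_n\mathcal S^\pm_n$. Thus $\mathcal S^-_\infty=\bigcup_{m\ge0}T^m\mathcal S^-$, each map being applied where it is defined.

Two $C^1$ hypersurfaces have the same tangent hyperplane at almost every common point. Hence $\mathcal S^\pm$ has a tangent hyperplane almost everywhere. Its skew-orthogonal complement is the *characteristic line*. For a compact set $F\subset\overline{\mathcal S^\pm}$ we have, by [Fe, 3.2.39],
$$\limsup_{r\to0}\ \mu(F^r)/r\le C\,\mathcal H(F).\tag{1.1}$$

**C. Monotonicity.** Two continuous transversal Lagrangian bundles $V_1,V_2$ are given on $\mathcal M$. For $v=v_1+v_2$ with $v_i\in V_i$ put $\mathcal Q(v)=\omega(v_1,v_2)$, and let
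$$\mathcal C=\{\mathcal Q\ge0\},\qquad \mathcal C'=\{\mathcal Q\le0\}.$$
We assume $DT\,\mathcal C\subset\mathcal C$. Equivalently, $\mathcal Q(DTv)\ge\mathcal Q(v)$ for all $v$ [LW, Theorem 4.4].

The coefficient of expansion is
$$\sigma(D_zT^n)=\inf_{\mathcal Q(v)>0}\sqrt{\mathcal Q(D_zT^nv)/\mathcal Q(v)}\ \ge 1.$$
It exceeds $1$ exactly when $D_zT^n$ maps every nonzero vector of $\mathcal C$ into the interior of $\mathcal C$. In that case we call both $z$ and $T^nz$ *strictly monotone*.

**D. Eventual alignment.** At $\mathcal H$-almost every $y\in\mathcal S^-$ all forward iterates are defined, and a characteristic vector $v$ satisfies $\mathcal Q(D_yT^nv)>0$ for some $n=n(y)\ge0$. The same holds for $\mathcal S^+$, with $T^{-1}$ and $-\mathcal Q$.

**E. Noncontraction.** There is $a>0$ such that $\|DT^nv\|\ge a\|v\|$ for all $n\ge0$ and $v\in DT\,\mathcal C$, wherever $T^n$ is defined. The same holds for $T^{-1}$ and $\mathcal C'$.

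**F. The Ansatz.** Call $y$ *expanding* if all forward iterates are defined at $y$ and $\mathcal Q(D_yT^nv)\to+\infty$ for every nonzero $v\in\mathcal C(y)$. The Ansatz requires $\mathcal H$-almost every point of $\mathcal S^-$ to be expanding. It requires the same of $\mathcal S^+$, with $T^{-1}$ and $-\mathcal Q$.

**Main Theorem.** *Assume A–E and one of the following:*

*(i) condition F holds;*

*(ii) $d=1$ and the bundles $V_1,V_2$ are $C^1$.*

*Then every strictly monotone point has a neighborhood which, for each $j\ge1$, is contained mod $0$ in one ergodic component of $T^j$.*

The discontinuous systems of [LW] satisfy A–F, with $\mathcal M$ the interior of their phase space. Here noncontraction is read in both directions of time, as their proof requires.

*Proper alignment* means that the characteristic lines of $\mathcal S^-$ and $\mathcal S^+$ lie strictly inside $\mathcal C$ and $\mathcal C'$, respectively. It implies D. Indeed, suppose $T^n$ mapped a subset of $\mathcal S^-$ of positive area into $\mathcal S^+$. Then at almost every point of this subset it would map one characteristic line to the other, contradicting C.

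Under F the intersection $\bigcap_n DT^{-n}\mathcal C'(T^ny)$ is a Lagrangian subspace [LW, Theorem 6.5]. Condition D then says only that the characteristic line is not in this stable subspace, which is a transversality condition in the spirit of [Ch]. The modified baker's map of [LW, §7] shows that it cannot be omitted.

**Theorem 1.1.** *There is a piecewise affine system with $d=2$ which satisfies all the hypotheses of [LW] except noncontraction, and which has the following property. For every $t$ there are $n$ and a point $z$ with $\sigma(D_zT^n)>t$, such that no neighborhood of $z$ lies in one ergodic component.*

**Theorem 1.2.** *Remove from a flat torus of dimension at least two finitely many disjoint convex bodies, with smooth boundaries and positive definite second fundamental forms. If the horizon is finite, the billiard in the remaining domain is ergodic.*

## §2. THE NEIGHBORHOOD AND ITS UNSTABLE MANIFOLDS

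Fix a strictly monotone point $p$. Since $T$ permutes the ergodic components of its powers, we may assume that $T^{-N}$ is defined at $p$ and that $\sigma(D_{T^{-N}p}T^N)>1$.

The construction of [LW, §8] needs only $\sigma>1$. It gives a neighborhood $\mathcal U$ of $p$ on whose closure $T^{-N}$ is defined, Darboux coordinates $(\xi,\eta)\in\mathbb R^d\times\mathbb R^d$, and a number $\rho<1$, such that over $\mathcal U$
$$DT^N\mathcal C\subset\{|d\eta|\le\rho|d\xi|\},\qquad \mathcal C'\subset\{|d\xi|\le\rho|d\eta|\}.\tag{2.1}$$
If $\mathcal U$ is small, compactness gives $\kappa<1$ such that all $v\in DT^N\mathcal C$ over $\mathcal U$ satisfy
$$\|v\|\asymp|d\xi(v)|\asymp\sqrt{\mathcal Q(v)},\qquad \mathcal Q(DT^{-N}v)\le\kappa^2\mathcal Q(v).\tag{2.2}$$
We may take the metric to be Euclidean in these coordinates. Fix a ball $\mathcal U'$ centered at $p$ with closure in $\mathcal U$. All scales $r,\delta$ below are small compared with its distance to $\partial\mathcal U$.

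The same construction applies to $T^{-1}$ near $T^{-N}p$. Estimates for unstable manifolds therefore give estimates for stable manifolds there, and the diffeomorphism $T^N$ carries these to a neighborhood of $p$. We take $\mathcal U'$ so small that both versions hold in it, and we prove only the unstable ones.

By (2.2) the Lyapunov exponents are nonzero almost everywhere in $\mathcal U$ [W]. We use the following consequences of the theory of [KS]; see also [LW, §§9–10] and [DM].

- Almost every $z\in\mathcal U$ has an immersed $d$-dimensional unstable manifold $W^u(z)$. All $T^{-m}$ are defined on it, and $T^{-m}W^u(z)$ is the part of $W^u(T^{-m}z)$ on which $T^m$ is defined.
- The tangent spaces of these manifolds and of their iterates are Lagrangian and lie in $\mathcal C$. The stable manifolds $W^s(z)$ have the symmetric properties.
- Both families are absolutely continuous. A null set meets almost every manifold in a null subset of that manifold, and the manifolds through a null subset of a transversal cover a null set.

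**Lemma 2.1 (Hopf).** *Let $f$ be the indicator of a set invariant under a power of $T$. Then $f(z)=f(z')$ for almost every pair $(z,z')\in\mathcal U\times\mathcal U$ such that $W^s(z)$ and $W^u(z')$ meet in $\mathcal U$.*

*Proof.* By the usual argument with time averages, there is a null set $Z$ off which $f$ is constant on each stable and each unstable manifold. For almost every $z$ the set $Z\cap W^s(z)$ is null in $W^s(z)$. By (2.1) the two families are transversal in $\mathcal U$. Hence the unstable manifolds through $Z\cap W^s(z)\cap\mathcal U$ cover a null set. ∎

Let $r^u(z)$ be the infimum of the lengths of the paths $[0,1)\to W^u(z)$ which start at $z$ and have no limit in $W^u(z)$. The infimum is unchanged if we admit only *regular* paths, that is, $C^1$ paths with nonvanishing derivative. Define $r^s$ likewise, and put $L=4/(1-\rho)$.

**Lemma 2.2.** *If $z,z'\in\mathcal U'$, $|z-z'|\le r$ and $r^s(z),r^u(z')\ge Lr$, then $W^s(z)$ and $W^u(z')$ meet in $\mathcal U$.*

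*Proof.* Let $R=r/(1-\rho)$. Lift radial segments to $W^u(z')$ and use (2.1). We find that $W^u(z')$ contains the graph through $z'$ of a $\rho$-Lipschitz map $\psi$, defined on the closed ball of radius $R$ about $\xi(z')$. Similarly $W^s(z)$ contains the graph of a $\rho$-Lipschitz map $\chi$ on the closed ball of radius $R$ about $\eta(z)$.

Since $\rho R+r=R$, each map takes its ball into the other. The fixed point of $\chi\circ\psi$ gives the intersection. ∎

**Definition 2.3.** A regular path $\gamma:[0,1)\to\mathcal U$ with $\gamma(0)=z\in\mathcal U'$ is *$m$-unstable* if $T^{-m-1}\gamma$ is defined and tangent to $\mathcal C$. Its *width* is $\int_\gamma|d\xi|$. It is a *cut of order $m$ at $z$* if, in addition, it has a limit $\gamma(1)\in\mathcal U$ and $T^{-m}\gamma(1)\in\mathcal S^-$.

The order of a cut is at least $N$, since $T^{-N}$ is defined on $\mathcal U$. Put $\lambda=\kappa^{1/N}$.

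**Lemma 2.4.** *Let $\gamma$ be an $m$-unstable path from $z$ of width less than $\delta$, where $m\ge N$. Let $k$ be the number of $j\in[1,m]$ with $T^{-j}z\in\mathcal U'$. Then $T^{-m}\gamma$ has length at most $C\lambda^k\delta$.*

*Proof.* By (2.2) and E, each path $T^{-j}\gamma$ with $j\le m$ has length at most $C\delta$. So it lies in $\mathcal U$ whenever $T^{-j}z\in\mathcal U'$.

The $\mathcal Q$-length $\int\sqrt{\mathcal Q}$ of $T^{-j}\gamma$ is nonincreasing in $j$. By (2.2) it drops by the factor $\kappa$ between $j$ and $j+N$ whenever $T^{-j}z\in\mathcal U'$ and $j+N\le m+1$.

Let $n\ge0$ be the last visit to $\mathcal U'$ with $n+N\le m+1$. At least $k-N$ visits occur up to time $n$, so $T^{-n}\gamma$ has $\mathcal Q$-length at most $C\lambda^k\delta$. By (2.2) its length obeys the same bound. Now apply E between the times $-m$ and $-n$. ∎

The next lemma is a version of [LW, Theorem 9.7].

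**Lemma 2.5.** *At almost every $z\in\mathcal U'$ with $r^u(z)<\delta$ there is a cut of width less than $\delta$.*

*Proof.* By recurrence, for almost every $z$ there is $r>0$ such that $T^{-m}z\in\mathcal U'\cap\{r^u>r\}$ for infinitely many $m$. Take a regular path $\gamma$ from $z$ in $W^u(z)$, of length less than $\delta$, with no limit in $W^u(z)$. It is $m$-unstable for every $m$, and it has a limit $\gamma(1)$ in $\mathcal U$.

Suppose $\gamma(1)\notin\mathcal S^-_\infty$. By Lemma 2.4, at some return time $m$ the path $T^{-m}\gamma$ is shorter than $r$. It then converges in $W^u(T^{-m}z)$ to the point $T^{-m}\gamma(1)$, at which $T^m$ is defined. So $\gamma$ converges in $W^u(z)$, a contradiction. ∎

## §3. INVARIANT SETS HAVE FINITE PERIMETER

Everything else we need about the sizes of the manifolds is contained in the following statement. It is proved in Sections 5 and 6.

**Tail Bound 3.1.** *Under the hypotheses of the Main Theorem there is $C_0\ge1$ with the following property. For every $\varepsilon>0$ there are sets $\Gamma^u\subset\mathcal S^-_\infty$ and $\Gamma^s\subset\mathcal S^+_\infty$, each a finite union of compact subsets of $C^1$ hypersurfaces, such that for all small $\delta$*
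$$\mu\{z\in\mathcal U':\ r^u(z)<\delta,\ \operatorname{dist}(z,\Gamma^u)\ge C_0\delta\}\le\varepsilon\delta,$$
*and the same holds with $s$ in place of $u$.*

Let $A$ be invariant under a power of $T$, and let $f$ be its indicator.

**Proposition 3.2.** *The function $f$ has locally bounded variation in $\mathcal U'$, and the measure $|Df|$ is carried by $\mathcal S^-_\infty\cup\mathcal S^+_\infty$.*

*Proof.* Let $f_\delta$ be the convolution of $f$ with a standard mollifier of radius $\delta$. The gradient of the mollifier has integral zero, so
$$|\nabla f_\delta(x)|\le C\delta^{-1-4d}\iint_{B(x,\delta)\times B(x,\delta)}|f(z)-f(z')|\,dz\,dz'.$$
Put $D_\delta=\{\min(r^u,r^s)<2L\delta\}$. By Lemmas 2.1 and 2.2 the integrand vanishes for almost every pair of points outside $D_\delta$. Hence
$$|\nabla f_\delta(x)|\le C\delta^{-1-2d}\mu(D_\delta\cap B(x,\delta)).$$
For an open set $V$ with closure in $\mathcal U'$, integration and lower semicontinuity of the variation give
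$$|Df|(V)\le C\liminf_{\delta\to0}\ \delta^{-1}\mu(D_\delta\cap V^\delta).\tag{3.1}$$

The $r$-neighborhoods of $\Gamma^u$ and $\Gamma^s$ have measure $O(r)$. So the Tail Bound with $\varepsilon=1$ shows that the right side of (3.1) is finite.

For general $\varepsilon$, the right side is at most $C\varepsilon$ if the closure of $V$ misses $\Gamma^u\cup\Gamma^s$. Thus $|Df|(\mathcal U'\setminus(\Gamma^u\cup\Gamma^s))\le C\varepsilon$. Letting $\varepsilon\to0$ proves the second claim. ∎

We recall De Giorgi's structure theorem [AFP, §3.5]. The measure $|Df|$ is the restriction of $\mathcal H$ to a countably rectifiable set $\partial^*A$, the reduced boundary. At each $x\in\partial^*A$ there is a half-space $P_x$, with $x$ on its boundary, such that
$$\mu\big((A\,\triangle\,P_x)\cap B(x,r)\big)=o(r^{2d}).\tag{3.2}$$
If $\Sigma$ is a $C^1$ hypersurface, then $\partial P_x$ is tangent to $\Sigma$ at almost every $x\in\partial^*A\cap\Sigma$.

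## §4. PROOF OF LOCAL ERGODICITY

It is enough to show that $Df=0$ in the ball $\mathcal U'$ for every $A$ as above. Suppose this fails. By Proposition 3.2, $\partial^*A$ meets $\mathcal S^-_\infty$ or $\mathcal S^+_\infty$ in a set of positive area. The two cases are symmetric, and we treat the first.

**Step 1. Stable manifolds are transversal to the boundary.** By D and the structure theorem there is a compact set $K\subset\partial^*A$ of positive area, contained in one $C^1$ hypersurface $\Sigma$, such that for every $x\in K$:

- $x\notin\mathcal S^+_\infty$;
- $\partial P_x$ is tangent to $\Sigma$ at $x$;
- a characteristic vector $v_x$ of $\Sigma$ satisfies $\mathcal Q(D_xT^nv_x)>0$ for some $n$.

Write $P_x=\{\ell_x<0\}$, where $\ell_x$ is affine and has a unit gradient.

Take $x_0$ in the support of $\mathcal H|_K$, and take its $n$. A Lagrangian subspace of a hyperplane contains the characteristic line of that hyperplane. Therefore no Lagrangian subspace in $DT^{-n}\mathcal C'(T^nx_0)$ is contained in $T_{x_0}\Sigma$. These subspaces form a compact set.

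At a point $z$ near $x_0$, the tangent space of any stable manifold lies in $DT^{-n}\mathcal C'(T^nz)$. Replace $K$ by its part in a small closed ball about $x_0$. By continuity there is then $c\in(0,1]$ with the following property:

(4.1) *For $x\in K$, the restriction of $\ell_x$ to any stable manifold has gradient of norm at least $c$ at all points close to $K$.*

**Step 2. Choice of a point and a scale.** Put $\theta=c/(4C_0L)$, and apply the Tail Bound with an $\varepsilon$ to be chosen shortly. Let $N_\delta$ be the union of the stable exceptional set at scale $2\delta$ and the unstable exceptional set at scale $L\theta\delta$. Then $\mu(N_\delta)\le3\varepsilon\delta$.

There is a constant $C_K$ such that $\mathcal H(K\cap B(z,2\delta))\le C_K\delta^{2d-1}$ for all $z$ and all small $\delta$. The theorems of Fubini and Fatou give
$$\int_K\liminf_{\delta\to0}\ \delta^{-2d}\mu\big(N_\delta\cap B(x,2\delta)\big)\,d\mathcal H(x)\le3C_K\varepsilon.$$
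Choose $\varepsilon$ so small that, on a subset of $K$ of positive area, the integrand is less than a quarter of the volume of a ball of radius $\theta$.

In this subset choose $x$ so that every hypersurface piece of $\Gamma^u$ containing $x$ is tangent to $\Sigma$ at $x$. Almost every point has this property. Write $\ell=\ell_x$. For small $\delta$ we have
$$\Gamma^u\cap B(x,3\delta)\subset\{|\ell|\le c\delta/4\}.$$
Also, $x$ is at a positive distance from $\Gamma^s$, since $x\notin\mathcal S^+_\infty$.

Combine these facts with (3.2). We obtain an arbitrarily small $\delta$ and a set $Z$, of measure less than half that of a ball of radius $\theta\delta$, such that on $B(x,2\delta)\setminus Z$:

(a) $f=1$ where $\ell<0$, and $f=0$ where $\ell>0$;

(b) $r^s\ge2\delta$;

(c) $r^u\ge L\theta\delta$ where $\ell\ge c\delta/2$.

**Step 3. The crossing.** Choose $z\in B(x,\theta\delta)\setminus Z$ with $\ell(z)<0$, such that the conclusion of Lemma 2.1 holds for almost every $z'$. Then $f(z)=1$.

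By (b) we can follow a line of steepest ascent of $\ell$ in $W^s(z)$ for the length $\delta$. By (4.1) we arrive at a point $w$ with
$$\ell(w)\ge(c-\theta)\delta,\qquad r^s(w)\ge\delta\ge L\theta\delta.$$

The set $B(w,\theta\delta)\setminus Z$ has positive measure and lies in $B(x,2\delta)$. Each of its points $z'$ satisfies $\ell(z')\ge(c-2\theta)\delta\ge c\delta/2$. So $f(z')=0$ by (a), while $W^u(z')$ meets $W^s(z)$ by (c) and Lemma 2.2. This contradicts the choice of $z$, and the Main Theorem follows from the Tail Bound. ∎

## §5. THE TAIL BOUND

Let $Y$ be the set of $z\in\mathcal U'$ at which there is a cut of width less than $\delta$. By Lemma 2.5 it suffices to prove the estimate with $Y$ in place of $\{r^u<\delta\}$.

For each $z\in Y$ choose such a cut $\gamma$ *of the least possible order* $m$. Put
$$w=T^{-m}z,\qquad y=T^{-m}\gamma(1)\in\mathcal S^-,$$
and let $k$ be as in Lemma 2.4. The path $T^{-m}\gamma$ joins $w$ to $y$, and
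$$\operatorname{length}(T^{-m}\gamma)\le C\lambda^k\delta.\tag{5.1}$$

**Lemma 5.1.** *Fix $k$ and a Borel set $V$. The points $z\in Y$ with this value of $k$ and with $w\in V$ lie in a set of measure at most $\mu(V)$.*

*Proof.* Let $V_m$ be the set of points of $V$ whose forward orbit, starting at time $0$, makes its $(k+1)$-st visit to $\mathcal U'$ at time $m$. These sets are disjoint, and the points in question lie in $\bigcup_mT^mV_m$. ∎

By (1.1), (5.1) and Lemma 5.1, the points with a given $k$ lie in a set of measure at most $C\lambda^k\delta$. Choose $k_0$ so that those with $k>k_0$ contribute at most $\varepsilon\delta/2$.

If $\gamma(1)\in\Gamma^u$, then $z$ is within $C\delta$ of $\Gamma^u$. So by Lemma 5.1, applied to $k=0,\dots,k_0$, it remains to prove the following.

(5.2) *For every $h>0$ there is a set $\Gamma^u$ as in the Tail Bound such that, for small $\delta$, the points $w$ for which $\gamma(1)\notin\Gamma^u$ lie in a set of measure at most $Ch\delta$.*

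**Cuts of low order.** Let $m_0$ be any integer. The compact set $\overline{\mathcal S^-}\cap(\partial\mathcal M\cup\mathcal S^+_{m_0})$ has zero area, by B and D. Take a relatively open neighborhood $Z$ of it in $\overline{\mathcal S^-}$ whose closure has area less than $h$. Put
$$\Gamma^u=\bigcup_{m\le m_0}T^m\big(\overline{\mathcal S^-}\setminus Z\big).$$
This set has the required form.

If $m\le m_0$ and $\gamma(1)\notin\Gamma^u$, then $y\in Z$, so $w$ is within $C\delta$ of $\overline Z$. By (1.1) these points satisfy (5.2). We are thus free to choose $m_0$ and to consider only $m>m_0$.

**Cuts of high order.**

**Lemma 5.2.** *Let $E$ be a compact set of expanding points. There are $m_1$ and $\zeta>0$ such that, for small $\delta$, the conditions $m\ge m_1$ and $y\in E^\zeta$ imply $\operatorname{dist}(w,\mathcal S^-)<h\delta$.*

*Proof.* Let $t$ be large. The continuous functions $\mathcal Q(DT^nv)$ increase to infinity on the compact set of unit vectors of $\mathcal C$ over $E$. By Dini's theorem there is $m_1$ such that
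$$\sqrt{\mathcal Q(DT^{m_1}v)}>t\|v\|$$
for all nonzero $v\in\mathcal C$ over $E$. By continuity the same holds over $E^{2\zeta}$ for some $\zeta>0$.

By (5.1) the path $T^{-m}\gamma$ lies in $E^{2\zeta}$ when $\delta$ is small. Its length is therefore at most $t^{-1}$ times the $\mathcal Q$-length of $\gamma$, hence at most $C\delta/t$. Take $t>C/h$. ∎

Now assume F. Choose a compact set $E\subset\mathcal S^-$ of expanding points with $\mathcal H(\overline{\mathcal S^-}\setminus E)<h$, and take $m_0=m_1$. For $m>m_0$, either $w$ is within $h\delta$ of $\mathcal S^-$, or it is within $C\delta$ of the compact set $\overline{\mathcal S^-}\setminus E^\zeta$. By (1.1) both sets of points have measure at most $Ch\delta$. This proves (5.2), and with it the Main Theorem in case (i). ∎

## §6. THE TAIL BOUND WITHOUT THE ANSATZ

Let $d=1$ and let $V_1,V_2$ be $C^1$. We have to treat the cuts of high order again. Their endpoints $y$ return to $\mathcal U$ at a late time, and we shall see that the non-expanding points which do so have small area. A neighborhood of a small set need not be small, however. We will show that $w$ lies on a coordinate segment through a point which itself returns late.

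The characteristic line of a curve is its tangent. For almost every $y_0\in\mathcal S^-$ take $n$ as in D. Straighten the line fields $V_1,V_2$ near $T^ny_0$, and pull the coordinates back by $T^n$. This gives a $C^1$ chart $(s,t)$ about $y_0$, on which $T^n$ is defined and
$$\mathcal C\subset DT^{-n}\mathcal C=\{ds\,dt\ge0\}.$$
If the chart is small, the part of $\mathcal S^-$ in it is contained in finitely many graphs of increasing $C^1$ functions $t=\phi(s)$. These functions are defined on the whole range of $s$.

Finitely many such charts, slightly shrunk, cover all of $\overline{\mathcal S^-}$ except for a compact set $F$ of area less than $h$. The points $w$ with $y\in F$ satisfy (5.2) by (1.1). Let $\widehat{\mathcal S}$ be the union of all the graphs, and let $n_0$ be the largest of the numbers $n$. Constants denoted by $C'$ may depend on these charts.

**Lemma 6.1.** *Suppose $y\notin F$, $m\ge n_0+N$ and $\delta$ is small. Then a coordinate segment of length at most $C'\delta$ joins $w$ to a point $y^*\in\widehat{\mathcal S}$ with $T^my^*\in\mathcal U$.*

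*Proof.* The path $\gamma^*=T^{-m}\gamma$ lies well inside one chart. It is regular and tangent to $\{ds\,dt\ge0\}$, so both coordinates are monotone along it in the same sense. Say they are nondecreasing.

For $\tau\in[0,1]$ let $\Pi_\tau$ be the closed coordinate rectangle, possibly degenerate, with opposite corners $w$ and $\gamma^*(\tau)$. Let $I$ be the set of $\tau$ such that $T^m$ is defined on $\Pi_\tau$ and $T^m\Pi_\tau\subset\mathcal U$. It is a relatively open interval containing $0$. We claim that it is closed.

Let $\tau\in I$. Over $\Pi_\tau$, the map $DT^m$ sends the positive quadrant into $DT^N\mathcal C$, where $d\xi$ vanishes on no nonzero vector. Therefore $\xi\circ T^m$ is monotone in $s$ and in $t$, in the same sense. Its values on $\Pi_\tau$ lie between $\xi(z)$ and $\xi(\gamma(\tau))$.

Now let $\tau^*=\sup I$, and let $u\in\Pi_{\tau^*}$, $u\ne w$. The straight segment from $w$ to $u$, with $u$ removed, lies in $\bigcup_{\tau<\tau^*}\Pi_\tau$. Its image under $T^m$ is a regular path from $z$, which is $i$-unstable for every $i<m-n$. By the preceding paragraph its width is at most that of $\gamma$. Hence it has a limit $z''\in\mathcal U$.

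If $T^{-i}z''\in\mathcal S^-$ for some $i<m-n$, this path would be a cut at $z$ of width less than $\delta$ and of order less than $m$. That contradicts the choice of $m$. So $T^{-(m-n)}$ is defined at $z''$, and by continuity it maps $z''$ to $T^nu$. Thus $T^m$ is defined at $u$ and $T^mu=z''\in\mathcal U$. This shows that $\tau^*\in I$, and so $I=[0,1]$.

Finally, the increasing graph through the corner $y$ of $\Pi_1$ meets one of the two sides of $\Pi_1$ issuing from $w$. Let $y^*$ be a point of intersection. The bound on the length follows from (5.1). ∎

By Fubini's theorem, the coordinate segments of this length through a Borel set $G\subset\widehat{\mathcal S}$ cover a set of measure at most $C'\delta\,\mathcal H(G)$. Fix this $C'$.

Choose a compact set $E\subset\widehat{\mathcal S}$ of expanding points, such that the remaining expanding points of $\widehat{\mathcal S}$ form a set $G_1$ of area less than $h/C'$. Take $m_1$ and $\zeta$ from Lemma 5.2.

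By (2.2), a point which visits $\mathcal U$ infinitely often in the future is expanding. Hence we can choose $m_0\ge\max(m_1,n_0+N)$ so that the non-expanding points of $\widehat{\mathcal S}$ visiting $\mathcal U$ after time $m_0$ form a set $G_2$ of area less than $h/C'$.

Let $m>m_0$ and $y\notin F$. If $y^*\in E$, then $y\in E^\zeta$ for small $\delta$, and Lemma 5.2 places $w$ within $h\delta$ of $\mathcal S^-$. Otherwise $y^*\in G_1\cup G_2$, and $w$ lies in a set of measure at most $2h\delta$. This proves (5.2), and with it the Main Theorem in case (ii). ∎

## §7. NONCONTRACTION CANNOT BE DROPPED

We prove Theorem 1.1. In this section $x,y,q,p$ are coordinates in $\mathbb R^4$, and $\omega=dx\wedge dy+dq\wedge dp$.

**The map.** Let $G(x,y)=(2x,y/2)$. Let $\Omega$ be the closure of the $G$-invariant staircase $\bigcup_{k\in\mathbb Z}G^k([1,2]\times[-1,1])$. Consider the four polygons
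$$R_\pm=\Omega\cap\{x\le2,\ 0\le\pm y\le8\},$$
$$R_0=\Omega\cap\{x\le\tfrac52,\ |y|\le2\},\qquad R_1=\Omega\cap\{x\le\tfrac52,\ |y|\le8\}.$$
The phase space is the disjoint union of their products with the square $0\le q,p\le1$.

On the square, $T$ acts by the baker's map
$$(q,p)\mapsto\big(8q-j,\ (p+j)/8\big),\qquad j=\lfloor8q\rfloor.$$
The action on $(x,y)$ depends on two walls, $X=1+p/4$ and $Y=4+4q$, evaluated before the step:
$$\begin{array}{c|c|l|l|c}
\text{rule}&\text{from}&\text{if}&(x,y)\text{ goes to}&\text{in}\\\hline
1&R_\pm&x<1,\ |y|<Y&G(x,y)&R_\pm\\
2&R_\pm&|y|>Y&(x,y)&R_1\\
3&R_\pm&x>1&(x-1,\ y\pm1)&R_0\\
4&R_0&x<X&G(x,y)&R_0\\
5&R_0&x>X&(x,y)&R_1\\
6&R_1&x<2X,\ |y|<Y/2&G^{-1}(x,y)&R_1\\
7&R_1&\pm y>Y/2&(x,y)&R_\pm\\
8&R_1&x>2X&(x,y)&R_0
\end{array}$$

For fixed $(q,p)$ this is a bijection up to boundaries:

- $R_\pm$ receives its parts $\{|y|<Y/2\}$ and $\{|y|>Y/2\}$ from rules 1 and 7.
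- $R_0$ receives $\{|y|>1\}$, $\{x<2X,\ |y|<1\}$ and $\{x>2X\}$ from rules 3, 4 and 8.
- $R_1$ receives $\{|y|>Y\}$, $\{x>X\}$ and $\{x<X,\ |y|<Y\}$ from rules 2, 5 and 6.

So $T$ is an invertible symplectic map, affine on each of finitely many polyhedral boxes. The closures of all the sets $\mathcal S^\pm_n$ are finite unions of three-dimensional polytopes, hence regular in the sense of [LW]. The Katok–Strelcyn conditions are trivial.

Every rule preserves the sign of $y$. The hypersurface $y=0$ ends up converging to the face $x=0$ of $R_1$, while its two sides are sent to different boxes. In this way the two sides are separated although no singularity runs along $y=0$. The baker's map serves to tilt the walls into alignment.

**The sectors.** Let $g=1/x$ on $R_\pm$ and $R_1$, and let $g=1/\max(x,1)$ on $R_0$. Put
$$u=(g\,dx,\ dq/g),\qquad u'=(dy/g,\ g\,dp),\qquad \mathcal Q=|u|^2-|u'|^2.$$
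Up to a constant factor this is the form of the Lagrangian pair $\{u'=\pm u\}$. The pair is continuous in the interior of the phase space. It degenerates on boundary faces $x=0$, as [LW] permits.

The derivative multiplies the two components of $u$ by numbers $\alpha_1,\alpha_2$, and those of $u'$ by their reciprocals. We always have $\alpha_2=8g/(g\circ T)\ge4$. Furthermore,
$$\alpha_1=x\ \text{ for rule 3},\qquad \alpha_1=\frac{2\max(x,1)}{\max(2x,1)}\ \text{ for rule 4},$$
and $\alpha_1=1$ for the other rules. So $T$ is monotone. Along an orbit, $\sigma(DT^n)$ is at least the smaller of the two products $\prod\alpha_1$ and $\prod\alpha_2$.

**Proper alignment.** The faces of the singularity sets are of the following kinds. The table gives a characteristic vector $v$ of each kind, and the slopes $s$ which occur.
$$\begin{array}{l|l|l|l|l}
\text{face}&v&\mathcal Q(v)&\text{in }\mathcal S^+&\text{in }\mathcal S^-\\\hline
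\pm y=sq+\text{const}&\partial_x\pm s\partial_p&g^2(1-s^2)&s=2,\,4&s=0,\,\frac14,\,\frac12\\
x=sp+\text{const}&\partial_y+s\partial_q&g^{-2}(s^2-1)&s=0,\,\frac14,\,\frac12&s=2,\,4\\
q=\text{const}&\partial_p&-g^2&\text{yes}&\text{no}\\
p=\text{const}&\partial_q&g^{-2}&\text{no}&\text{yes}
\end{array}$$
Thus $\mathcal Q(v)<0$ on $\mathcal S^+$ and $\mathcal Q(v)>0$ on $\mathcal S^-$. In particular, all forward iterates are defined at almost every point of $\mathcal S^-$, and all backward iterates at almost every point of $\mathcal S^+$.

**The Ansatz.** Consider an infinite forward orbit with $y\ne0$ whose digits $j$ contain arbitrarily long runs of $7$'s. We claim that it uses rule 3 infinitely often.

If it does not, then $(x,y)$ eventually stays on one $G$-orbit, which has only finitely many points in $R_1$. In the middle of a long run of $7$'s, $X$ and $Y$ stay just below $5/4$ and $8$. At these finitely many positions, rules 2 and 8 are then not used.

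During such a stretch the point moves by rule 4 until rule 5 applies, then by rule 6 until rule 7 applies, and then by rule 1 until rule 3 applies. This takes a bounded number of steps, which is a contradiction. The same argument works for backward orbits.

Each use of rule 3 either has $\alpha_1\ge3/2$, or is followed by a step of rule 4 with $\alpha_1=2$. So on the orbits just considered both products $\prod\alpha_i$ tend to infinity, and the orbit is expanding.

The function $y$ vanishes identically on no singular face. The coordinate $q$, which determines the future digits, is nonconstant on each face of $\mathcal S^-$. The coordinate $p$, which determines the past digits, is nonconstant on each face of $\mathcal S^+$. Hence the Ansatz holds. For the same reason almost every point of the phase space is strictly monotone.

**Failure of local ergodicity.** Take a point $z$ of the box over $R_0$ with $y=0$, $0<x<2^{-n}$ and irrational $q$. Its next $n$ steps use rule 4 with $\alpha_1=2$, so $\sigma(D_zT^n)\ge2^n$. Every neighborhood of $z$ meets both invariant sets $\{y>0\}$ and $\{y<0\}$ in positive measure.

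Noncontraction does fail, since $n$ steps of rule 6 shrink the vector $\partial_x\in\mathcal C$ by the factor $2^{-n}$. Theorem 1.1 is proved. ∎

## §8. APPLICATION TO DISPERSING BILLIARDS

We prove Theorem 1.2. Let the torus have dimension $d+1$. Let $\nu$ be the outer unit normal of the scatterers and $\mathcal K=D\nu>0$ their curvature operator.

The space $\mathcal M$ consists of the unit vectors $(q,v)$ based on the scatterers with $\cos\varphi=\langle v,\nu\rangle>0$. We give it the product metric. The map $T$ is the collision map, and $d\mu=\cos\varphi\,dq\,dv$. The set $\mathcal S^+$ consists of the vectors whose next meeting with a scatterer is tangential. The lengths of the flights are bounded above, and they are bounded below by some $\tau_0>0$.

**Conditions A and B.** The vectors whose ray is tangent to a given lift of a scatterer, other than the one they start from, form a smooth hypersurface. Finitely many of these hypersurfaces cover $\overline{\mathcal S^+}$.

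Each of them is transversal to $\partial\mathcal M$. Indeed, at a grazing vector, moving $q$ in the direction $v$ leaves the line unchanged to first order, but changes $\cos\varphi$. The corresponding statements for $\mathcal S^-$ follow by reversibility.

By the implicit function theorem, the first two derivatives of $T$ at $z$ are bounded by a power of $1/\cos\varphi(Tz)$. Turning $v$ by an angle $O(\cos\varphi(Tz))$ makes the ray parallel to the tangent plane at the point of impact, so that it misses that scatterer. Therefore
$$\operatorname{dist}(z,\partial\mathcal M\cup\mathcal S^+)\le C\cos\varphi(Tz).$$
The Katok–Strelcyn conditions follow.

**Condition C.** We describe a tangent vector by its orthogonal Jacobi field $(J,J')$, where $J$ is the component of $dq$ orthogonal to $v$ and $J'=dv$. In free flight $J'$ is constant. At a collision, differentiation of $v_+-v_-=2\cos\varphi\,\nu$ gives
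$$J'_+-J'_-=2\cos\varphi\,\mathcal K\,dq+2\big(\langle J'_+,\nu\rangle+\langle v_+,\mathcal K\,dq\rangle\big)\nu.\tag{8.1}$$
So $|J|$ is continuous, and $\langle J,J'\rangle$ jumps by $2\cos\varphi\,\langle\mathcal K\,dq,dq\rangle$.

Let $\mathcal Q$ be the value of $\langle J,J'\rangle$ just before the collision. It is the form of the Lagrangian pair $\{J'=0\}$, $\{J=0\}$. If the next flight has length $\tau$, then
$$\mathcal Q\circ DT-\mathcal Q=2\cos\varphi\,\langle\mathcal K\,dq,dq\rangle+\tau|J'_+|^2,$$
which is positive definite. Hence C holds, and every point outside $\mathcal S^+\cap\mathcal S^-$ is strictly monotone.

**Condition D.** At a point of tangency, the lines tangent to a scatterer are given to first order by $\langle J,\nu\rangle=0$. The characteristic vector is therefore $J=0$, $J'=\nu$. For this field $\langle J,J'\rangle$ is negative before the tangency and positive after it. So the singularity sets are properly aligned.

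**Condition E.** The normal component of (8.1) gives $|\langle v_+,\mathcal K\,dq\rangle|\le C(|J'_-|+|J'_+|)$. Write $dq=J_++sv_+$ with $|s|\le|dq|$, and substitute this for the second factor of $\langle\mathcal K\,dq,dq\rangle$. Since $\mathcal K$ is positive definite, we get
$$|dq|\le C\big(|J|+|J'_-|+|J'_+|\big).\tag{8.2}$$

Let $u\in DT\,\mathcal C$. Then $\langle J,J'\rangle\ge0$ from the previous collision on. So $|J|$ is nondecreasing, and at the end of each flight it is at least $\tau_0|J'|$. By (8.2), $\|u\|$ is at most a constant times the value of $|J|$ at the next collision. That value is at most $\|DT^nu\|$ for every $n\ge1$.

For $u\in DT^{-1}\mathcal C'$ we have $\langle J,J'\rangle\le0$ until the next collision, and the same argument runs backwards.

**Condition F.** For a nonzero vector of $\mathcal C$, the function $|J|$ is convex in time. After one step it has a positive derivative. Hence $\langle J,J'\rangle=|J|\,\frac{d}{dt}|J|\to+\infty$ along every infinite forward orbit. The backward statement is symmetric. Together with D this gives F.

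**Ergodicity.** The Main Theorem applies at every point outside the closed set $\mathcal S^+\cap\mathcal S^-$. By D this set has zero area, so it does not disconnect the manifold of collisions with a given scatterer. Each such manifold therefore lies in one ergodic component.

If there were several components, the scatterers would split into two families with no set of flights of positive measure between them. A shortest segment joining the two families is orthogonal to the scatterers at both ends and meets no other scatterer. It and all nearby flights would join the two families, a contradiction. So $T$ is ergodic, and so is its suspension, the billiard flow. ∎
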